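\documentclass[11pt]{article}

\usepackage{amssymb,amsmath}
\usepackage{theorem}

\title{\bf Closed Poisson manifolds in the Morita class\\ of a taut Dirac structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\xist}{\xi_{\mathrm{st}}}
\newcommand{\xiot}{\xi_{\mathrm{ot}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\newtheorem{definition}[lemma]{Definition}
\theorembodyfont{\rm}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{proof}{{\sc Proof:}}{{\hspace*{\fill} $\square$\\}}
\numberwithin{equation}{section}

\begin{document}

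\maketitle

\begin{abstract}
We prove that a Dirac structure on a closed manifold whose leaves form a taut cooriented foliation of codimension one can be turned, by a pull-back and a gauge transformation, into a Poisson structure on a closed $5$-manifold. In the integrable case the Morita class does not change. This is a foliated version of Gompf's theorem on fundamental groups of symplectic manifolds. The proof finds closed Donaldson hypersurfaces in symplectic foliations with concave boundary. As applications, we realize every outer automorphism of a finitely presented group by a symplectomorphism of a closed $4$-manifold, determine the Morita classes of closed cosymplectic manifolds, and construct closed symplectic manifolds having, below the middle dimension, the homotopy type of $K\vee\CP^\infty$ for any finite connected complex $K$.
\end{abstract}

\section{Introduction}

A Dirac structure decomposes a manifold into leaves carrying closed $2$-forms, and it is a Poisson structure when these forms are nondegenerate. A gauge transformation adds to all of them the restrictions of one global closed $2$-form. Bursztyn and Radko \cite{BR03} showed that gauge transformations preserve the Morita class \cite{Xu91} of an integrable Poisson manifold. They used this to classify generic Poisson structures on $S^2$ up to Morita equivalence, by trees labeled with modular periods. The theory was later extended to Dirac structures \cite{BCWZ04,Xu04}, and the classification to other surfaces \cite{BW04} and to a class of log symplectic manifolds \cite{Vi18}.

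A classification of this kind has two parts: one must find the invariants, and one must decide which of their values occur on closed Poisson manifolds. On surfaces the second part is easy, since every bivector field is Poisson. In higher dimensions it is an existence problem for symplectic forms. If there is a single leaf, the answer is known. The only Morita invariant is the fundamental group \cite{Xu91}, and by Gompf's theorem \cite{Go95} every finitely presented group occurs in dimension four. Equivalently, every closed presymplectic manifold is Morita equivalent to a closed symplectic $4$-manifold.

The next case is that of leaves of codimension one. It includes the singular loci of log symplectic manifolds \cite{GMP14}, which replace the zero curves of \cite{BR03} in higher dimensions. A given foliation often admits no leafwise symplectic form, even when the formal obstructions vanish \cite{Be01}. Meigniez \cite{Me16} realized the holonomy pseudogroups of taut foliations on $3$-manifolds. This forgets the fundamental groups of the leaves, which are Morita invariants. Donaldson's method lowers the dimension of a foliation while keeping these groups \cite{Ma09,MPP18}, but it starts from a foliation that is already symplectic. To our knowledge the problem was open even for fibrations over the circle, where it asks which automorphisms of groups are induced by symplectomorphisms of closed manifolds.

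In this paper we solve the problem for all taut foliations:

\begin{quote}
\emph{Every integrable Dirac structure on a closed manifold whose leaves form a taut cooriented foliation of codimension one is Morita equivalent to a Poisson structure on a closed $5$-manifold.}
\end{quote}

The $h$-principles of Eliashberg and Murphy \cite{EM23} and of Bertelson and Meigniez \cite{BM24} produce symplectic forms with prescribed topology, but only on manifolds with a concave boundary. Our main step is to show that such a manifold contains a \emph{closed} symplectic hypersurface satisfying the Lefschetz theorem. We obtain it by adding to a Donaldson section \cite{Do96} an exactly holomorphic section that is exponentially large near the boundary. The use of a dominant section to keep a hypersurface away from a given set goes back to Auroux, Gayet and Mohsen \cite{AGM01}, who treated isotropic submanifolds. Exponentials of plurisubharmonic functions play a related role in \cite{GP17}. The overall plan, of discarding the bad part of a space by passing to hyperplane sections, is that of the Godeaux--Serre construction.

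The sections are arranged as follows.

In Section \ref{sec:dirac} we recall Dirac structures of corank one and give a condition under which a pull-back followed by a gauge transformation preserves the Morita class.

In Section \ref{sec:holes} we modify a taut foliation along a closed transversal so that it becomes symplectic, at the cost of a concave boundary. The $h$-principles that we quote are stated there.

In Section \ref{sec:hyper} we construct the closed hypersurface and prove the Lefschetz theorem for each leaf.

Section \ref{sec:main} contains the main result, Theorem \ref{thm:main}. We also show that dimension five is optimal and that the construction cannot be carried out in codimension two. We do not treat non-taut foliations.

Section \ref{sec:applic} gives three applications. Every outer automorphism of a finitely presented group is induced by a symplectomorphism of a closed symplectic $4$-manifold. The Morita classes of closed cosymplectic manifolds with compact leaves correspond to such automorphisms, up to conjugation and inversion. Lastly, Gompf's theorem extends from fundamental groups to homotopy types below the middle dimension, up to a wedge summand $\CP^\infty$.

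\section{Dirac structures of corank one}\label{sec:dirac}

Foliations have codimension one and are cooriented, except in Example \ref{ex:hopf}. Closed foliated manifolds are assumed connected, and leaves carry their manifold topology. A map is $j$-connected if it is bijective on $\pi_i$ for $i<j$ and onto on $\pi_j$.

\subsection{Pull-backs and gauge transformations}

A Dirac structure $L$ on $M$ has \textbf{corank one} if its leaves form a foliation $\F$. It is then the same thing as a pair $(\F,\Omega_L)$, where $\Omega_L$ is a leafwise closed $2$-form, and it is Poisson exactly when $\Omega_L$ is nondegenerate. We write $L_\F=(\F,0)$. If $B\in\Omega^2(M)$ is closed and $f:P\to M$ is transverse to $\F$, the gauge transform and the pull-back of $L$ are
\[
\tau_B(L)=(\F,\ \Omega_L+B|_\F),\qquad f^!L=(f^{-1}\F,\ f^*\Omega_L).
\]

A foliation of a compact manifold is \textbf{taut} if some closed transversal meets every leaf. A \textbf{calibration} of $\F$ is a closed $2$-form on $M$ that is nondegenerate on the leaves.

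\begin{definition}
A map $f:P\to M$ is \textbf{leafwise $j$-connected} if it is transverse to $\F$ and $f^{-1}(\Or)\to\Or$ is $j$-connected for every leaf $\Or$.
\end{definition}

For $j\geq 1$ the sets $f^{-1}(\Or)$ are the leaves of $f^{-1}\F$, and such maps are closed under composition.

\subsection{Morita equivalence}

An integrable Dirac structure has a source-simply-connected presymplectic groupoid, possibly non-Hausdorff \cite{BCWZ04}. A \textbf{Morita equivalence} between presymplectic groupoids $(G_1,\Omega_1)$ and $(G_2,\Omega_2)$ is a principal bibundle $S$ with a closed $2$-form $\omega_S$ whose pull-back under $(g_1,x,g_2)\mapsto g_1xg_2$ is $\Omega_1+\omega_S+\Omega_2$ \cite{Xu04}. Two integrable Dirac manifolds are \textbf{Morita equivalent} if their source-simply-connected groupoids are. For Poisson manifolds this is the notion used in \cite{Xu91,BR03}.

\begin{proposition}\label{prop:morita}
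Let $L$ be an integrable Dirac structure of corank one on $M$, let $f:P\to M$ be leafwise $2$-connected, and let $B$ be a closed $2$-form on $P$. Then $\tau_B(f^!L)$ is integrable and Morita equivalent to $L$.
\end{proposition}

\begin{proof}
Let $(G,\Omega)$ be the source-simply-connected groupoid of $L$, with source $\mathbf{s}$ and Dirac target map $\mathbf{t}$. Put
\[
S=\{(p,g)\;|\;f(p)=\mathbf{t}(g)\},\qquad
H=\{(p,g,q)\;|\;f(p)=\mathbf{t}(g),\ \mathbf{s}(g)=f(q)\}.
\]
Since $f$ is transverse to the leaves and meets all of them, $H$ is a Lie groupoid over $P$ and $S$ is a principal $(H,G)$-bibundle. With the pull-back of $\Omega$, the groupoid $H$ integrates $f^!L$. With the form $\Omega+\mathbf{t}^*B-\mathbf{s}^*B$ it therefore integrates $\tau_B(f^!L)$; see \cite[Sec.~4]{BR03} and \cite{Xu04}. Multiplicativity of $\Omega$ shows that $\omega_S=\Omega+\mathrm{pr}_P^*B$ makes $S$ a Morita equivalence.

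The source fiber of $H$ at $q$ is the pull-back of the principal bundle $\mathbf{t}:\mathbf{s}^{-1}(f(q))\to\Or$ under the $2$-connected map $f^{-1}(\Or)\to\Or$. Hence it has a $2$-connected map to $\mathbf{s}^{-1}(f(q))$, and so it is connected and simply connected.
\end{proof}

\section{Calibrated foliations with holes}\label{sec:holes}

\begin{definition}\label{def:holes}
A \textbf{calibrated foliation with holes} is a compact manifold $X$ with a foliation $\F$, a calibration $\omega$, and a Hermitian line bundle $\Lb$ with a unitary connection of curvature $-i\omega$, subject to the following condition. There are a closed manifold $Y$, possibly disconnected or empty, a contact form $\alpha$ on $Y$, and a collar
\[
S^1\times Y\times[\tfrac12,2]\ \ni\ (t,y,r),\qquad \partial X=\{r=\tfrac12\},
\]
on which $\F=\ker dt$ and $\Lb$ is trivial with connection $d-ir\alpha$.
\end{definition}

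Thus $\omega=d(r\alpha)$ on the collar, and the leaves have concave boundary. It will be important in Section \ref{sec:hyper} that $\alpha$ does not depend on $t$.

\subsection{Three $h$-principles}

Contact structures are cooriented. A \textbf{Liouville cobordism} is a compact manifold with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the Liouville vector field is transverse to the boundary. This field points inward along the negative boundary and outward along the positive one. We use the following results.

\begin{theorem}[Borman, Eliashberg and Murphy \cite{BEM15}]\label{thm:BEM}
On a closed connected manifold, every almost contact structure is homotopic to an overtwisted contact structure. The space of contact structures with a fixed overtwisted disk is weakly homotopy equivalent, by inclusion, to the space of almost contact structures with that overtwisted disk.
\end{theorem}

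\begin{theorem}[Eliashberg and Murphy \cite{EM23}]\label{thm:EM}
Let $n\geq3$, and let $\xi_-,\xi_+$ be contact structures on $S^{2n-1}$ that are homotopic as almost contact structures. If $\xi_-$ is overtwisted, then $S^{2n-1}\times[0,1]$ is a Liouville cobordism with negative boundary $\xi_-$ and positive boundary $\xi_+$.
\end{theorem}

The third is the foliated $h$-principle of \cite{BM24}, in the case where the Lee form is zero.

\begin{theorem}[Bertelson and Meigniez \cite{BM24}]\label{thm:BM}
Let $V$ be a compact manifold of dimension $2n+1\geq5$, with a taut foliation transverse to the boundary. Suppose that $\partial V=\partial_-V\sqcup\partial_+V$, where each part is a union of components and meets every leaf. Then every leafwise nondegenerate $2$-form is homotopic, through such forms, to $d\lambda$ for a leafwise $1$-form $\lambda$ whose Liouville vector field points inward along $\partial_-V$ and outward along $\partial_+V$.
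\end{theorem}

\subsection{Loops of contact spheres}

A loop $\xi_t$, $t\in S^1$, of contact structures defines a bundle of contact manifolds over $S^1$. By Gray's theorem, homotopic loops define isomorphic bundles. We call the loop \textbf{trivial} if its bundle is isomorphic to a product.

A \textbf{Liouville bundle} is a fiber bundle over $S^1$ with a fiberwise $1$-form making each fiber a Liouville cobordism. Two of them can be glued along isomorphic boundary bundles, after multiplying the form of the upper one by a large constant and inserting a piece of the symplectization. The same applies to a boundary component of $V$ in Theorem \ref{thm:BM}, if its leaves are the fibers of a bundle over $S^1$.

Let $n\geq 3$, and write $S=S^{2n-1}$, with its standard contact structure $\xist$.

\begin{lemma}\label{lem:loops}
Let $\xi_t$ be a loop of contact structures on $S$ that is homotopic, through loops of almost contact structures, to a constant loop $\zeta$.
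\begin{itemize}
\item[i)] There is a Liouville bundle whose positive boundary is $\xi_t$ and whose negative boundary is trivial. Its fiber is homeomorphic to $S\times[0,1]$.
\item[ii)] If $\zeta=\xist$, there is a Liouville bundle whose negative boundary is the disjoint union of $\xi_t$ and a trivial loop, and whose positive boundary is $S^1\times(S,\xist)$. Its fiber is homeomorphic to $S\times[0,1]$ minus a ball.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta_{t,\sigma}$ be the homotopy, with $\zeta_{t,0}=\xi_t$ and $\zeta_{t,1}=\zeta$, and fix $p\in S$. The group $GL^+(T_pS)$ acts transitively on the linear almost contact structures with the given orientation. By homotopy lifting and isotopy extension, there are diffeomorphisms $\Phi_{t,\sigma}$ fixing $p$, with $\Phi_{t,1}=\mathrm{Id}$, such that the value of $\Phi_{t,\sigma}^*\zeta_{t,\sigma}$ at $p$ is constant. We pull back by them and then apply Darboux's theorem with parameters. This replaces $\xi_t$ by an isomorphic loop that is independent of $t$ on a Darboux ball $B_0$ around $p$. After shrinking $B_0$ and perturbing the homotopy, we may assume that $\zeta_{t,\sigma}=\xi_0$ on $B_0$ for all $t,\sigma$.

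Now suppose that we modify $(B_0,\xi_0)$ away from its boundary, independently of $t$, so that it contains an overtwisted disk. The same modification applies to every $\zeta_{t,\sigma}$. So the new loop is homotopic to a constant one through almost contact structures with a fixed overtwisted disk. By Theorem \ref{thm:BEM}, \emph{the new loop is trivial}.

Choose an overtwisted structure $\xiot$ on $S$ homotopic to $\xist$, and an overtwisted disk in it.

To prove $i)$, let $C$ be a cobordism from $\xiot$ to $\xist$ given by Theorem \ref{thm:EM}, and let $\widehat C$ be its completion at both ends. The Liouville flow expands volume, and $C$ has finite volume. Hence almost every trajectory that enters $C$ leaves it through the positive boundary. Choose such a trajectory that misses the overtwisted disk, and a small closed ball $b\subset (S,\xist)$ around its exit point. The trajectories through $b$ form a copy $\widehat b\subset\widehat C$ of the symplectization of $b$.

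The standard sphere minus a point is the standard contact $\R^{2n-1}$. So a neighborhood of $K=S\setminus\mathrm{int}\,b$ has a contact embedding into $B_0$. In the symplectization of each $\xi_t$, replace the symplectization of $K$ by $\widehat C\setminus\mathrm{int}\,\widehat b$. The two pieces agree along the symplectization of $\partial b$, and also at the positive end. The positive end of the result is therefore still $\xi_t$. Its negative end is a modification of the kind just considered, and so is trivial. Since arcs in $S\times\R$ are unknotted, the inserted piece is the product of a ball with $\R$. Truncating both ends gives the required bundle.

To prove $ii)$, take the disjoint union of the product cobordisms over $\xi_t$ and over $\xiot$. Attach a Weinstein $1$-handle to the positive boundary, with one foot in $B_0$ and the other away from the overtwisted disk. The new positive boundary is the loop $\xi_t\#\xiot$, which is trivial. Its fiber is overtwisted and homotopic to $\xist$. We finish by attaching the product of $S^1$ with a cobordism from Theorem \ref{thm:EM}.
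\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop:holes}
Let $\F$ be a foliation of a closed manifold $M$ of dimension $2n+1\geq7$ such that $T\F$ has a complex structure. Let $\gamma$ be an embedded closed transversal meeting every leaf. Then there is a calibrated foliation with holes $X$, obtained from $M$ by replacing a tube $S^1\times B$ around $\gamma$ by a fiber bundle over $S^1$. The fiber $Q$ of this bundle is homeomorphic to $\CP^n$ minus three balls, and the copies of $Q$ replace the plaques $\{t\}\times B$ in the leaves.

Moreover, there is a leafwise $2$-connected map $X\to M$.
\end{proposition}

\begin{proof}
Let $\omega_0$ be a leafwise nondegenerate $2$-form. Complex vector bundles over $S^1$ are trivial. So we can choose the tube, with $B\subset\C^n$ a ball and $\F=\ker dt$, so that after a homotopy $\omega_0$ is the standard form on it.

Remove two disjoint small balls $B_\pm$ from the interior of $B$, and call the remainder $A$. Put
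\[
V=M\setminus\big(S^1\times\mathrm{int}(B_+\cup B_-)\big),\qquad \partial_\pm V=S^1\times\partial B_\pm .
\]
The manifold $A$ deformation retracts onto the union of $\partial B$, $\partial B_+$ and an arc joining them. We can therefore redefine $\omega_0$ on $S^1\times A$, independently of $t$ and without changing it near $\partial B$, so that it induces the almost contact structure of $\xist$ on $\partial B_+$, oriented as a boundary component of $A$.

Every leaf of $V$ meets both $\partial_\pm V$, and also the closed transversal $S^1\times\{a\}$ for $a\in\mathrm{int}\,A$. Theorem \ref{thm:BM} gives a leafwise Liouville form on $V$. It induces loops of contact structures on $\partial B_\pm$. These are homotopic, as loops of almost contact structures, to the constant loops induced by $\omega_0$. Attach the bundle of Lemma \ref{lem:loops}$(i)$ to $\partial_-V$, and that of Lemma \ref{lem:loops}$(ii)$ to $\partial_+V$.

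We obtain a foliated manifold $V'$ with a leafwise Liouville form $\lambda$, all of whose boundary bundles are trivial. Add pieces of symplectizations to $V'$. We may then assume that $\lambda=r\alpha$ on a collar of the negative boundary, as in Definition \ref{def:holes}. We may also assume that a collar of the positive boundary is the product of $S^1$ with a round shell in $\C^n$, on which $\lambda$ is the standard radial Liouville form $\lambda_0$. Extend $\lambda$ to a $1$-form on $V'$ that has no $dt$ component in these collars. Give the trivial line bundle over $V'$ the connection $d-i\lambda$.

Take a multiple of the Fubini--Study form that is the curvature of a line bundle, and is so large that $\CP^n$ contains a Darboux ball containing the shell. Over this ball the line bundle is trivial, with connection $d-i\lambda_0$. So we can glue $S^1\times(\CP^n\setminus\text{ball})$ to the positive boundary of $V'$, together with the line bundles and their connections. The result is $X$. Its calibration is $d\lambda$ on $V'$, and the pull-back of the form of $\CP^n$ elsewhere.

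Define $X\to M$ to be the identity outside a slightly larger tube and the projection to $\gamma$ on the inserted bundle. In between, interpolate radially in each plaque. This map preserves $t$, so it is transverse to $\F$. The preimage of a leaf $\Or$ is obtained from $\Or$ by replacing a locally finite family of balls by copies of the simply connected manifold $Q$. The map to $\Or$ is bijective on $\pi_1$ by van Kampen's theorem. It is onto on $\pi_2$ because $2$-spheres in $\Or$ can be pushed off the balls.
\end{proof}

\section{Closed hypersurfaces}\label{sec:hyper}

\subsection{Approximately holomorphic sections}

Let $(N,\Omega)$ be a symplectic manifold with a compatible almost complex structure $J$ and associated metric $g$. Let $\Lb$ be a Hermitian line bundle of curvature $-i\Omega$. Derivatives of sections of $\Lb^k$ are measured in the metric $kg$. A sequence $\sigma_k$ of sections of $\Lb^k$ is \textbf{approximately holomorphic} if, on compact sets,
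\[
|\nabla^j\sigma_k|\leq C_j,\qquad |\nabla^j\dbar\sigma_k|\leq C_jk^{-1/2},
\]
with constants independent of $k$. Multiplication by a fixed smooth function preserves this property.

We need Mohsen's relative form of Donaldson's transversality theorem \cite{Mo19}; see also \cite{IMP00,Ma09}. Its proof adds to $\sigma_k$ a combination of Gaussian sections centered on a net in $H$, so it involves only a neighborhood of $H$.

\begin{theorem}\label{thm:mohsen}
Let $H\subset N$ be a compact real hypersurface, possibly with boundary, and let $D=TH\cap JTH$. Let $\sigma_k$ be approximately holomorphic near $H$, and let $\delta>0$. Then there are $\eta>0$ and an approximately holomorphic sequence $\sigma'_k$ near $H$ such that, on $H$ and for $k$ large,
\[
|\sigma'_k-\sigma_k|+|\nabla(\sigma'_k-\sigma_k)|\leq\delta,
\qquad
|\sigma'_k|+\big|(\nabla\sigma'_k)|_D\big|\geq\eta .
\]
\end{theorem}

\subsection{A section that is large on the holes}

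Let $X$ be a calibrated foliation with holes, with leaves of dimension $2n\geq4$. Put $\xi=\ker\alpha\subset TY$. Choose a compatible almost complex structure $J$ on $T\F$ which, on the collar, is independent of $t$, preserves $\xi$, and maps $r\partial_r$ to the Reeb field of $\alpha$. Then
\begin{equation}\label{eq:type}
dr+ir\alpha\ \text{ has type }(1,0)\text{ and vanishes on }\xi .
\end{equation}
Derivatives of sections over $X$ are taken along the leaves, and are measured in $k$ times the leafwise metric.

\begin{proposition}\label{prop:section}
There are constants $c,C>0$ such that, for every large $k$, the bundle $\Lb^k$ has a section $s$ with the following properties:
\begin{itemize}
\item[i)] $|s|+|\nabla s|\geq c$ on $X$;
\item[ii)] $|\dbar s|+|d^\nabla\dbar s|\leq Ck^{-1/2}$ on $X$;
\item[iii)] $s\neq0$ and $\partial_r|s|<0$ along $\partial X$.
\end{itemize}
\end{proposition}

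\begin{proof}
\textbf{Step 1.} Apply Theorem \ref{thm:mohsen} to the hypersurface $\{r=1\}$ in $(Y\times(\frac12,2),d(r\alpha))$, starting from the zero sequence, and multiply by a cut-off function of $r$. We get approximately holomorphic sections $\rho_k$, supported in a fixed compact set, with
\[
|\rho_k|+\big|(\nabla\rho_k)|_\xi\big|\geq4\eta\quad\text{on }\{r=1\}
\]
for some $\eta>0$. If $Y$ is empty, we take $\rho_k=0$ and any $\eta>0$.

\textbf{Step 2.} Prolong the collar slightly beyond $\partial X$. Let $\vartheta$ be a $1$-form defining $\F$ and equal to $dt$ on the collar. For small $\epsilon$, the form $\omega+d(u\vartheta)$ is symplectic on $X\times(-\epsilon,\epsilon)$, where $u$ is the last coordinate. It corresponds to the connection $\nabla-iu\vartheta$ on $\Lb$. Extend $J$ to a compatible almost complex structure on this manifold, which over the collar is a product with $J\partial_u=\partial_t$. Along $X=\{u=0\}$ we have $TX\cap JTX=T\F$.

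Over the collar, the factor $e^{-ku^2/2}$ has covariant derivative $-ku(du+i\,dt)e^{-ku^2/2}$, of type $(1,0)$. Hence the sections $e^{-ku^2/2}\rho_k$, extended by zero, are approximately holomorphic. Apply Theorem \ref{thm:mohsen} to them, with $H=X$ and $\delta=2\eta$, and restrict the result to $X$. We obtain sections $\sigma_k$ with bounded derivatives that satisfy $ii)$ and, for some $\eta'>0$,
\begin{equation}\label{eq:both}
|\sigma_k|+|\nabla\sigma_k|\geq\eta'\ \text{ on }X,\qquad
|\sigma_k|+\big|(\nabla\sigma_k)|_\xi\big|\geq2\eta\ \text{ on }\{r=1\}.
\end{equation}
The strip $T_k=\{|r-1|\leq k^{-3/4}\}$ has width $O(k^{-1/4})$ in the rescaled metric. Since the second derivatives of $\sigma_k$ are bounded, for large $k$ we get
\begin{equation}\label{eq:strip}
|\sigma_k|+\big|(\nabla\sigma_k)|_\xi\big|\geq\eta\quad\text{on }T_k .
\end{equation}

\textbf{Step 3.} Let $\chi(r)$ equal $1$ for $r\leq\frac32$ and vanish near $r=2$. In the trivialization over the collar, define
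\[
e_k=\chi(r)\,e^{-k(r-1)},
\]
and extend it by zero. We set $s=\sigma_k+e_k$.

For $r\leq\frac32$ we have $\nabla e_k=-k(dr+ir\alpha)e_k$. By (\ref{eq:type}), in this region
\begin{equation}\label{eq:e}
\dbar e_k=0,\qquad (\nabla e_k)|_\xi=0,\qquad |\nabla e_k|\geq c_1k^{1/2}|e_k|,
\end{equation}
with $c_1>0$ independent of $k$. For $r\geq\frac32$, the section $e_k$ and its derivatives are exponentially small in $k$. This proves $ii)$.

Along $\partial X$ we have $e_k=e^{k/2}$ and $\partial_re_k=-ke^{k/2}$, while $\sigma_k$ and $\nabla_{\partial_r}\sigma_k$ grow at most polynomially in $k$. This proves $iii)$.

For $i)$ we consider three regions. Where $r\leq1-k^{-3/4}$, we have $|e_k|\geq\exp(k^{1/4})$, so $|s|\geq1$ for large $k$. Where $r\geq1+k^{-3/4}$, and outside the collar, $|e_k|+|\nabla e_k|$ tends uniformly to zero. There (\ref{eq:both}) gives $|s|+|\nabla s|\geq\eta'/2$.

Finally, suppose that $|s|+|\nabla s|<\eta/2$ at a point of $T_k$. Then $\nabla e_k=\nabla s-\nabla\sigma_k$ is bounded independently of $k$ at this point. So $|e_k|=O(k^{-1/2})$ there, by (\ref{eq:e}). Also $(\nabla\sigma_k)|_\xi=(\nabla s)|_\xi$, again by (\ref{eq:e}). Therefore
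\[
|\sigma_k|+\big|(\nabla\sigma_k)|_\xi\big|\leq|s|+|\nabla s|+|e_k|<\eta/2+O(k^{-1/2}),
\]
which contradicts (\ref{eq:strip}) for large $k$.
\end{proof}

\subsection{The Lefschetz theorem}

For $\partial X=\emptyset$, the next result is due to Mart\'inez Torres, del Pino and Presas \cite{MPP18}. The Hessian estimate in its proof is Donaldson's \cite{Do96}.

\begin{theorem}\label{thm:lefschetz}
Let $X$ be a calibrated foliation with holes, with leaves of dimension $2n\geq4$. There is a compact submanifold $W$ of codimension two, without boundary and contained in the interior of $X$, such that the inclusion $W\to X$ is leafwise $(n-1)$-connected and $\omega|_W$ calibrates the induced foliation.
\end{theorem}

\begin{proof}
Let $s$ be as in Proposition \ref{prop:section}, with $k$ large, and put $W=s^{-1}(0)$. It misses $\partial X$ by $iii)$. Along $W$ we have $|\dbar s|<|\partial s|$, by $i)$ and $ii)$. Hence $\nabla s:T\F\to\Lb^k$ is onto and has a symplectic kernel \cite[Sec.~1]{Do96}. So $W$ is a submanifold transverse to $\F$, and $\omega|_W$ is a calibration.

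Off $W$, put $h=\log|s|$, and consider the leafwise $1$-forms $a=\nabla s/s$ and $b=\dbar s/s=\frac12(a+i\,a\circ J)$. Since $\mathrm{Re}\,a=dh$ and $da=-ik\omega$, we have
\begin{equation}\label{eq:ddc}
d(dh\circ J)=k\omega+2\,\mathrm{Im}\,db,\qquad db=\frac{d^\nabla\dbar s}{s}-a\wedge b .
\end{equation}
At a leafwise critical point of $h$ the form $a$ is imaginary, so $|\nabla s|\leq2|\dbar s|=O(k^{-1/2})$. By $i)$ we get $|s|\geq c/2$ there, and then $|db|=O(k^{-1/2})$ by $ii)$. Evaluate (\ref{eq:ddc}) on $(v,Jv)$. For large $k$ it follows that the leafwise Hessian at such a point satisfies
\begin{equation}\label{eq:hess}
\mathrm{Hess}\,h\,(v,v)+\mathrm{Hess}\,h\,(Jv,Jv)<0\qquad\text{for }v\neq0 .
\end{equation}
A subspace on which such a quadratic form is nonnegative meets its image under $J$ only in $0$. So the form has index at least $n$.

Now fix $k$. For small $\epsilon$, the set $U=\{|s|\leq\epsilon\}$ is a disk bundle over $W$ whose fibers lie in leaves, and $h$ has no leafwise critical points on $U\setminus W$. The set $X'=\{|s|\geq\epsilon\}$ is compact. The leafwise gradient of $h$ points into $X'$ along $\partial U$, and out of $X'$ along $\partial X$. By compactness, these two conditions and (\ref{eq:hess}) are stable in the following sense. They hold for any function on a leaf of $X'$ whose first and second derivatives are uniformly close enough to those of $h$, with (\ref{eq:hess}) understood at the critical points of that function.

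Let $\Or$ be a leaf of $X$. It carries a proper function $\varrho\geq0$ with bounded first and second derivatives. Indeed, a partition of unity subordinate to a finite foliated atlas induces one, $\{\chi_\Pi\}$, subordinate to the plaques $\Pi$ of $\Or$. We may take $\varrho=\sum_\Pi\mathrm{dist}(x_0,\Pi)\chi_\Pi$, for a base point $x_0\in\Or$.

For small $\epsilon'>0$, perturb $h+\epsilon'\varrho$ to a Morse function on $\Or\cap X'$. This function is proper and bounded below, and all its critical points have index at least $n$. Its downward gradient flow can leave $\Or\cap X'$ only through $\partial U$. So, up to homotopy, $\Or$ is obtained from $\Or\cap U$ by attaching cells of dimension at least $n$. As $\Or\cap U$ deformation retracts onto $\Or\cap W$, the inclusion $\Or\cap W\to\Or$ is $(n-1)$-connected.
\end{proof}

With the restriction of $\Lb$, the manifold $W$ is again a calibrated foliation with holes, now with empty boundary. So the theorem can be iterated.

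\section{Morita equivalence of Dirac and Poisson structures}\label{sec:main}

\begin{theorem}\label{thm:foliation}
Let $\F$ be a foliation of a closed manifold $M$, and let $m\geq2$. Then $\F$ is taut if and only if there are a closed manifold $P$ of dimension $2m+1$ and a leafwise $2$-connected map $f:P\to M$ such that $f^{-1}\F$ has a calibration.
\end{theorem}

\begin{proof}
Suppose that $P$ exists, with calibration $\omega$. The closed form $\omega^m$ is a volume form on the leaves, so $f^{-1}\F$ is taut \cite{Su76}. The map $f$ sends a closed transversal meeting every leaf to a closed transversal of $\F$ with the same property.

Conversely, let $\F$ be taut. Fix $j>m$, let $M'$ be the sphere bundle of $T^*\F\oplus\R^{2j}$, and put $M_1=M'\times S^{2j-1}$. The projection $M_1\to M$ is a bundle with $(2j-2)$-connected fibers. So it is leafwise $2$-connected, and the induced foliation $\F_1$ is taut.

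Let $\F'$ be the induced foliation of $M'$. The bundle $T\F'\oplus\R$ is the pull-back of $T\F\oplus T^*\F\oplus\R^{2j}$, which has a complex structure. So $T\F'$ is the sum of a complex bundle and a trivial line. The same is true of $TS^{2j-1}$, and hence $T\F_1$ has a complex structure. Its rank $2n$ satisfies $n\geq 2j-1>m$.

Perturb a closed transversal of $\F_1$ meeting every leaf so that it is embedded. Proposition \ref{prop:holes} gives a calibrated foliation with holes $X$ and a leafwise $2$-connected map $X\to M_1$. Apply Theorem \ref{thm:lefschetz} $n-m$ times. The first application removes the boundary. Each one is made to leaves of dimension at least $2m+2\geq6$, so each inclusion is leafwise $2$-connected. Let $P$ be the last submanifold, and let $f$ be the composition $P\to X\to M_1\to M$.
\end{proof}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $L$ be a Dirac structure of corank one on a closed manifold $M$, with taut foliation, and let $m\geq2$. Then there are a closed manifold $P$ of dimension $2m+1$, a leafwise $2$-connected map $f:P\to M$ and a closed $2$-form $B$ on $P$ such that
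\[
\pi=\tau_B(f^!L)
\]
is a Poisson structure. If $L$ is integrable, then so is $\pi$, and $(P,\pi)$ is Morita equivalent to $(M,L)$.
\end{theorem}

\begin{proof}
Take $P$, $f$ and a calibration $\omega$ from Theorem \ref{thm:foliation}. Since $P$ is compact, $f^*\Omega_L+\kappa\omega$ is nondegenerate on the leaves for a large constant $\kappa$. Put $B=\kappa\omega$, and apply Proposition \ref{prop:morita}.
\end{proof}

In particular, every closed integrable Poisson manifold of corank one with taut foliation is Morita equivalent to one of dimension five.

\begin{remark}
For $M=F\times S^1$, foliated by copies of a closed manifold $F$, the leaves of $P$ are closed symplectic manifolds with fundamental group $\pi_1(F)$. This recovers Gompf's theorem. The fundamental groups of the leaves are Morita invariants, being the component groups of the isotropy groups. Taking $F=T^3$, we see that dimension five cannot be replaced by dimension three.
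\end{remark}

\begin{example}\label{ex:hopf}
The existence of $P$ fails in codimension two. Foliate $S^3$ by the Hopf circles. Suppose that $f:P\to S^3$ is leafwise $2$-connected, that $P$ is closed, and that the leaves of $P$ are symplectic. Then $P\to S^2$ is a fiber bundle whose fiber $Y$ is a closed symplectic $2m$-manifold with $\pi_1(Y)=\Z$. Comparison with the Hopf fibration gives $\pi_1(P)=0$.

In the real Serre spectral sequence, a generator $a\in H^1(Y)$ therefore has $d_2a=u\neq0$ in $H^2(S^2)$. The symplectic class $w$ has $d_2w\in\R\,ua$. Since $aw^m=0$ and $a^2=0$, we get
\[
0=d_2(aw^m)=uw^m\neq0,
\]
a contradiction.
\end{example}

\section{Applications}\label{sec:applic}

\subsection{Automorphisms of fundamental groups}

The Morita self-equivalences of a connected symplectic manifold form the group $\mathrm{Out}(\pi_1)$ \cite{BW04}. The next result says that, for a closed manifold, each of them becomes a symplectomorphism on a suitable closed member of the Morita class.

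\begin{theorem}\label{thm:nielsen}
Let $N$ be a finitely presented group, and let $\phi\in\mathrm{Out}(N)$. There are a closed symplectic $4$-manifold with fundamental group $N$ and a symplectomorphism of it that induces $\phi$.
\end{theorem}

\begin{proof}
We first recall why $\phi$ is induced by a diffeomorphism. Let $K$ be a finite $2$-complex with fundamental group $N$. By Whitehead's form of Tietze's theorem \cite{Wh39}, any isomorphism between the fundamental groups of two finite $2$-complexes is induced by a simple homotopy equivalence, after wedging each with finitely many $2$-spheres. We apply this to two copies of $K$. The two numbers of spheres agree, by the Euler characteristic. So we may assume that $\phi$ is induced by a simple self-equivalence of $K$.

Let $E$ be a regular neighborhood of $K$ in a Euclidean space of large dimension. By the uniqueness of stable parallelizable thickenings \cite{Wa66}, the self-equivalence is homotopic to a diffeomorphism of $E$. Restricting it to $F=\partial E$ gives a diffeomorphism of a closed manifold with fundamental group $N$ that induces $\phi$.

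Apply Theorem \ref{thm:foliation}, with $m=2$, to the mapping torus $M\to S^1$ of this diffeomorphism, foliated by its fibers. The composition $P\to M\to S^1$ is a proper submersion, and hence a fiber bundle. The map $f$ identifies the fundamental group of its fiber with $N$, and the outer monodromy with $\phi$. The kernel of the calibration is a connection on this bundle. Its holonomy is symplectic, because the calibration is closed.
\end{proof}

\subsection{Morita classes of cosymplectic manifolds}

A \textbf{cosymplectic manifold} is a manifold $Z$ with a nowhere zero closed $1$-form $\theta$ and a calibration $\omega$ of $\F=\ker\theta$. Its Poisson structure is $\tau_\omega(L_\F)$. To a closed manifold with a nowhere zero closed $1$-form $\theta$ we attach its \textbf{period pair} $(\Gamma,\chi)$, where $\Gamma$ is the fundamental group and $\chi=[\theta]:\Gamma\to\R$.

Part $i)$ below is a standard groupoid computation; compare \cite{Vi18}. The new statements are $ii)$ and $iii)$.

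\begin{theorem}\label{thm:cosymp}
\begin{itemize}
\item[i)] Two closed cosymplectic manifolds are Morita equivalent if and only if their period pairs are isomorphic, up to multiplying $\chi$ by a nonzero constant.
\item[ii)] The period pair of any closed manifold with a nowhere zero closed $1$-form is that of a closed cosymplectic $5$-manifold.
\item[iii)] A pair $(\Gamma,\chi)$ with $\chi(\Gamma)\cong\Z$ is the period pair of a closed cosymplectic manifold if and only if $\ker\chi$ is finitely presented.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\theta$ be a nowhere zero closed $1$-form on a closed manifold $Z$, and let $h:\widetilde Z\to\R$ be a primitive on the universal cover. The flow of a lifted vector field on which $\theta$ equals $1$ trivializes $h$. So the fibers of $h$ are the universal covers of the leaves. The source-simply-connected groupoid of $L_\F$ is therefore $\big((\widetilde Z\times_h\widetilde Z)/\Gamma\big)\times\R$. The bibundle $\widetilde Z\times\R$, with the form $\pm dh\wedge du$, makes it Morita equivalent to the symplectic groupoid
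\[
\Gamma\ltimes T^*\R\rightrightarrows\R,
\]
where $\Gamma$ acts by translations through $\chi$. Up to isomorphism, this groupoid depends only on $(\Gamma,\chi)$ up to scale.

Conversely, consider a Morita equivalence between two such groupoids. Dividing by the identity components of the isotropy groups gives a Morita equivalence of the action groupoids $\Gamma\ltimes\R$. Since $\R$ is simply connected, this is given by an isomorphism of the groups and an equivariant diffeomorphism of $\R$. If the periods are dense, the derivative of this diffeomorphism is constant. If they are discrete, the two homomorphisms $\chi$ have the same kernel and cyclic images. In both cases they are proportional.

Thus the period pair, up to scale, is a complete Morita invariant of $L_\F$. Gauge transformations preserve the Morita class, and $i)$ follows.

For $ii)$, recall that the foliation defined by a closed $1$-form on a closed manifold is taut. Take $P$, $f$ and $\omega$ from Theorem \ref{thm:foliation}, with $m=2$. Then $(P,f^*\theta,\omega)$ is cosymplectic, and it is Morita equivalent to $L_\F$ by Proposition \ref{prop:morita}. After rescaling $f^*\theta$, it has the same period pair.

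In $iii)$, discrete periods mean that the leaves are the fibers of a bundle over $S^1$. Then $\ker\chi$ is the fundamental group of a closed manifold, and so is finitely presented. Conversely, if $N=\ker\chi$ is finitely presented, then $\Gamma=N\rtimes_\phi\Z$ for some $\phi$. The mapping torus of the symplectomorphism in Theorem \ref{thm:nielsen} realizes the pair.
\end{proof}

In particular, the Morita classes of closed cosymplectic manifolds with compact leaves are in bijection with the pairs $(N,\phi)$, where $N$ is finitely presented and $\phi\in\mathrm{Out}(N)$, taken up to isomorphism and $\phi\mapsto\phi^{-1}$.

\begin{remark}
Each component $Z$ of the singular locus of a closed orientable log symplectic manifold is cosymplectic, with $\theta$ normalized to be $1$ on the modular vector field \cite{GMP14}. On a surface, $Z$ is a circle and its period pair is the modular period of \cite{BR03}. Conversely, every closed cosymplectic $Z$ is a component of the singular locus of $\omega+\frac{d\varphi}{\sin\varphi}\wedge\theta$ on $Z\times S^1$. So Theorem \ref{thm:cosymp} describes the period pairs that occur for such log symplectic manifolds, and shows that all of them occur in dimension six. We do not decide here which collections of them can occur together on one closed manifold.
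\end{remark}

\subsection{Homotopy types of closed symplectic manifolds}

Theorem \ref{thm:lefschetz} controls more than the fundamental group, and this gives information even about a single leaf.

\begin{theorem}
For every finite connected complex $K$ and every $m\geq2$, there is a closed symplectic $2m$-manifold with an $m$-connected map to $K\vee\CP^\infty$.
\end{theorem}

\begin{proof}
Let $F$ be the boundary of a regular neighborhood of $K$ in a Euclidean space of dimension so large that $F\to K$ is $m$-connected. Run the proof of Theorem \ref{thm:foliation} for $M=F\times S^1$. Then $M_1=F_1\times S^1$, where $F_1$ has dimension $2n>2m$ and $F_1\to F$ is $m$-connected. Take $\gamma=\{\mathrm{pt}\}\times S^1$.

A leaf $\Or$ of $X$ is homeomorphic to a connected sum of $F_1$ and $\CP^n$, minus two balls. Filling in the balls and collapsing the neck gives a $(2n-1)$-connected map $\Or\to F_1\vee\CP^n$. Hence $\Or$ has an $m$-connected map to $K\vee\CP^\infty$.

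The leaf $\Or\cap P$ of $P$ is a closed symplectic $2m$-manifold. Each application of Theorem \ref{thm:lefschetz} is made to leaves of dimension at least $2m+2$, so the inclusion $\Or\cap P\to\Or$ is $m$-connected.
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{AGM01} D. Auroux, D. Gayet, J.-P. Mohsen, \emph{Symplectic hypersurfaces in the complement of an isotropic submanifold}, Math. Ann. 321 (2001), 739--754.

\bibitem{Be01} M. Bertelson, \emph{Foliations associated to regular Poisson structures}, Commun. Contemp. Math. 3 (2001), 441--456.

\bibitem{BM24} M. Bertelson, G. Meigniez, \emph{Conformal symplectic structures, foliations and contact structures}, J. Symplectic Geom. 22 (2024).

\bibitem{BEM15} M. S. Borman, Y. Eliashberg, E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.

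\bibitem{BCWZ04} H. Bursztyn, M. Crainic, A. Weinstein, C. Zhu, \emph{Integration of twisted Dirac brackets}, Duke Math. J. 123 (2004), 549--607.

\bibitem{BR03} H. Bursztyn, O. Radko, \emph{Gauge equivalence of Dirac structures and symplectic groupoids}, Ann. Inst. Fourier 53 (2003), 309--337.

\bibitem{BW04} H. Bursztyn, A. Weinstein, \emph{Picard groups in Poisson geometry}, Mosc. Math. J. 4 (2004), 39--66.

\bibitem{Do96} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem{EM23} Y. Eliashberg, E. Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023), 1--29.

\bibitem{GP17} E. Giroux, J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017), 963--997.

\bibitem{Go95} R. E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

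\bibitem{GMP14} V. Guillemin, E. Miranda, A. R. Pires, \emph{Symplectic and Poisson geometry on $b$-manifolds}, Adv. Math. 264 (2014), 864--896.

\bibitem{IMP00} A. Ibort, D. Mart\'inez Torres, F. Presas, \emph{On the construction of contact submanifolds with prescribed topology}, J. Differential Geom. 56 (2000), 235--283.

\bibitem{Ma09} D. Mart\'inez Torres, \emph{The geometry of 2-calibrated manifolds}, Port. Math. 66 (2009), 427--512.

\bibitem{MPP18} D. Mart\'inez Torres, \'A. del Pino, F. Presas, \emph{The foliated Lefschetz hyperplane theorem}, Nagoya Math. J. 231 (2018), 115--127.

\bibitem{Me16} G. Meigniez, \emph{Realizing compactly generated pseudo-groups of dimension one}, J. Math. Soc. Japan 68 (2016), 1747--1775.

\bibitem{Mo19} J.-P. Mohsen, \emph{Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces}, Ann. Fac. Sci. Toulouse Math. 28 (2019), 655--706.

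\bibitem{Su76} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.

\bibitem{Vi18} J. Villatoro, \emph{Stacks in Poisson geometry}, Ph.D. thesis, arXiv:1806.01939.

\bibitem{Wa66} C. T. C. Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology 5 (1966), 73--94.

\bibitem{Wh39} J. H. C. Whitehead, \emph{Simplicial spaces, nuclei and $m$-groups}, Proc. London Math. Soc. 45 (1939), 243--327.

\bibitem{Xu91} P. Xu, \emph{Morita equivalence of Poisson manifolds}, Comm. Math. Phys. 142 (1991), 493--509.

\bibitem{Xu04} P. Xu, \emph{Momentum maps and Morita equivalence}, J. Differential Geom. 67 (2004), 289--333.

\end{thebibliography}
\end{footnotesize}

\end{document}
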